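\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\cf}{{\rm cf}}
\newcommand{\dom}{{\rm dom}}
\newcommand{\Col}{{\rm Col}}
\newcommand{\Add}{{\rm Add}}
\newcommand{\rest}{{\restriction}}
\newcommand{\bA}{{\mathbb A}}\newcommand{\bB}{{\mathbb B}}
\newcommand{\bH}{{\mathbb H}}\newcommand{\bJ}{{\mathbb J}}
\newcommand{\bL}{{\mathbb L}}\newcommand{\bP}{{\mathbb P}}
\newcommand{\bQ}{{\mathbb Q}}\newcommand{\bR}{{\mathbb R}}
\newcommand{\bS}{{\mathbb S}}\newcommand{\bT}{{\mathbb T}}
\newcommand{\QED}{\hfill\vrule width 6pt height 6pt depth 0pt\medskip}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{claim}{Claim}[theorem]
\newtheorem{fact}[theorem]{Fact}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{problem}[theorem]{Problem}

\title{The generalized Souslin hypothesis\\ and cardinal invariants of Boolean algebras}
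\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent Relative to a proper class of supercompact cardinals, it is consistent that no regular uncountable cardinal carries a Souslin tree. In our model cellularity, topological density and algebraic density agree on interval algebras and commute with all their ultraproducts. The main step also shows that, consistently with GCH, the successor of every singular cardinal has the strong tree property.
\end{abstract}

\noindent{\em Mathematics Subject Classification}\\
primary: 03E35, 03E05, 03G05,\quad secondary: 03E55, 06E15

\setcounter{section}{-1}
\section{Introduction}

Ros{\l}anowski and Shelah \cite{RS}, following Monk (see \cite{Mo}), compare the cardinal invariants of an ultraproduct of Boolean algebras with those of its factors. One question recurs throughout this subject: if a strict inequality between invariants is consistent, is there an example in ZFC? Often there is, because pcf theory supplies one at the successor of a singular cardinal.

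The oldest question of this kind concerns the cellularity $c$ and the topological density $d$:
\begin{description}
\item[$(S)$]\qquad is there an interval Boolean algebra $B$ with $c(B)<d(B)$?
\end{description}
An interval algebra with $c(B)\leq\mu<d(B)$ exists exactly when there is a $\mu^+$-Souslin tree (see \cite{To}). Souslin's problem is the case $\mu=\aleph_0$. The {\em generalized Souslin hypothesis} says that there are no Souslin trees at any cardinal. We prove that it is consistent, so $(S)$ has no example in ZFC. Both theorems below are relative to the consistency of a proper class of supercompact cardinals.
\medskip

\noindent{\bf Theorem A.} {\em It is consistent that GCH holds and that the successor of every singular cardinal has the strong tree property.}
\medskip

\noindent{\bf Theorem B.} {\em It is consistent that there is no $\lambda$-Souslin tree for any regular uncountable $\lambda$. In the model every uncountable limit cardinal is singular and strong limit, and for every successor cardinal $\lambda$ either there are no $\lambda$-Aronszajn trees or all of them are special.}
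\medskip

Section 1 gives a criterion for the strong tree property at the successor of a singular cardinal and deduces Theorem A. It does not depend on the rest of the paper.

In Section 2 we prove a chain condition for forcing notions which specialize trees. In Section 3 we use it to remove the Souslin trees from two successive cardinals, in a way which keeps the criterion applicable. Section 4 proves Theorem B. In Section 5 we return to Boolean algebras and ultraproducts.
\bigskip

\noindent{\bf History:} Souslin trees were eliminated at $\aleph_1$ by Solovay and Tennenbaum \cite{ST}. At $\aleph_2$ this was done by Mitchell \cite{Mi}, and with CH by Laver and Shelah \cite{LS}. Golshani and Hayut \cite{GH2} specialized the Aronszajn trees at all successors of regular cardinals simultaneously. This left the successors of singular cardinals.

Magidor and Shelah \cite{MS} proved the tree property at the successor of a singular limit of strongly compact cardinals, and forced it at $\aleph_{\omega+1}$. See \cite{Si}, \cite{Ne} for later models and \cite{Fo}, \cite{Ad} for the strong tree property. Golshani and Hayut \cite{GH1} obtained the tree property on any countable initial segment of the successors of singular cardinals. To our knowledge neither Theorem A, even for the ordinary tree property, nor Theorem B was known.

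The argument of \cite{MS} has two steps: find a narrow system inside the tree, then find a branch through that system. Lambie-Hanson \cite{LH} showed that the second step can be arranged at all cardinals at once. The first step, however, used a genuinely large cardinal, and the known models collapse that cardinal in a specially chosen way. Our new ingredient (Lemmas \ref{sat} and \ref{narrow}) performs the first step with only a generic ultrafilter added by closed forcing.

The tree of conditions in Lemma \ref{sat} adapts the branch lemma of \cite{MS}, and the passage from a narrow system to a branch follows \cite{MS} and \cite{LH}. Section 2 adapts the separation argument of \cite{LS}. The idea of specializing names for trees comes from \cite{GH2}.
\bigskip

\noindent{\bf Notation:} In forcing, $p\leq q$ means that $p$ is stronger. A forcing is {\em $\nu$-closed} if decreasing sequences of length $<\nu$ have lower bounds. A partial order is {\em $\nu$-directed} if its subsets of size $<\nu$ have upper bounds. A {\em $V$-ultrafilter} on $X$ is an ultrafilter of ${\cal P}(X)^V$. It is {\em $\nu$-complete} if it is closed under intersections of sequences which lie in $V$ and have length $<\nu$.

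A supercompact $\kappa$ is {\em indestructible} if it stays supercompact after any $\kappa$-directed closed forcing \cite{La}. We often use Easton's lemma: if $\bP$ is $\nu$-cc and $\bQ$ is $\nu$-closed, then $\bP$ is $\nu$-cc in $V^{\bQ}$ and $\bQ$ adds no sequences of length $<\nu$ to $V^{\bP}$. For standard facts on iterations, term forcing and lifting embeddings see \cite{Cu}. All Boolean algebras whose invariants we consider are infinite.

\section{Successors of singular cardinals}

\subsection{A criterion.}
In this subsection $\mu$ is a singular strong limit cardinal, $\theta=\cf(\mu)$, and $\langle\mu_i:i<\theta\rangle$ is an increasing sequence of regular cardinals above $\theta$ with limit $\mu$.

\begin{definition}
A {\em $\mu$-system} is an inverse system $\langle T_z:z\in\Lambda\rangle$ of nonempty sets of size $\leq\mu$ over a $\mu^+$-directed partial order $\Lambda$. For $y\leq z$ and $t\in T_z$ we write $t\rest y$ for the image of $t$ in $T_y$. A {\em thread} is an element of the inverse limit.
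\end{definition}

Suppose that every $\mu$-system has a thread. Taking $\Lambda=\mu^+$ we see that there are no $\mu^+$-Aronszajn trees. Taking $\Lambda=[\tau]^{\leq\mu}$ for all $\tau$ we get the strong tree property at $\mu^+$.

If a $\chi^+$-directed order is the union of $\chi$ sets, then one of these sets is cofinal. We use this without comment.

\begin{definition}
$\circledast_\mu$ is the following statement. For every cardinal $\chi$ with $\theta\leq\chi<\mu$ and every $\mu^+$-directed $\Lambda$ there is a $\theta^+$-closed forcing which forces that:
\begin{description}
\item[(a)] there is a $\chi^+$-complete $V$-ultrafilter on $\Lambda$ containing all the cones $\{z:z\geq y\}$,
\item[(b)] $\Lambda$ is $\chi^+$-directed.
\end{description}
\end{definition}

\begin{theorem}\label{crit}
If $\circledast_\mu$ holds then every $\mu$-system has a thread.
\end{theorem}

Fix a $\mu$-system and write $T_z=\bigcup_{i<\theta}T^i_z$ with $0<|T^i_z|\leq\mu_i$. A {\em weak thread} for a forcing $\bR$ is a sequence of names $\langle\dot u_z:z\in\Lambda\rangle$ such that $\bR$ forces:
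\begin{itemize}
\item $\dot u_z$ is a $\theta^+$-complete $V$-ultrafilter on $T_z$,
\item if $y\leq z$ then $\dot u_y$ is the image of $\dot u_z$ under $t\mapsto t\rest y$.
\end{itemize}
For $r\in\bR$ let $A^r_z$ be the quotient of ${\cal P}(T_z)$ by the ideal $\{X:r\Vdash X\notin\dot u_z\}$. Taking preimages embeds $A^r_y$ into $A^r_z$ when $y\leq z$. We regard these embeddings as inclusions and put $A^r=\bigcup_zA^r_z$. This Boolean algebra belongs to $V$, and each of its subsets of size $\leq\mu$ is contained in a single $A^r_z$.

\begin{lemma}\label{sat}
For every weak thread for a $\theta^+$-closed forcing $\bR$ there are $r\in\bR$ and a regular $\sigma<\mu$ such that $A^r$ satisfies the $\sigma$-cc.
\end{lemma}

\noindent PROOF: Suppose not. We choose conditions $r_\eta$ for $\eta\in\prod_{k<i}\mu_k$, $i\leq\theta$, which decrease as $\eta$ is extended. At limit lengths we take lower bounds.

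Let $\eta$ have length $i<\theta$. The algebra $A^{r_\eta}$ has $\mu_i$ pairwise disjoint nonzero elements. So there are $z_\eta\in\Lambda$, sets $X_{\eta,\xi}\subseteq T_{z_\eta}$ and conditions $r_{\eta^\frown\xi}\leq r_\eta$ (for $\xi<\mu_i$) such that
\[r_{\eta^\frown\xi}\Vdash X_{\eta,\xi}\in\dot u_{z_\eta},\qquad r_\eta\Vdash X_{\eta,\xi}\cap X_{\eta,\zeta}\notin\dot u_{z_\eta}\quad\mbox{for }\xi\neq\zeta.\]
As $\mu$ is strong limit, there are only $\mu$ sequences $\eta$ of length $<\theta$. Let $z$ be above all the $z_\eta$.

For each $b\in\prod_{k<\theta}\mu_k$ choose $r'_b\leq r_b$ and $i_b<\theta$ with $r'_b\Vdash T^{i_b}_z\in\dot u_z$, and put
\[F_b=\{X\subseteq T_z^{i_b}:r'_b\Vdash X\in\dot u_z\}.\]
There are at most $\sum_{i<\theta}2^{2^{\mu_i}}=\mu$ pairs $(i_b,F_b)$. By K\"onig's theorem there are more than $\mu$ sequences $b$. Hence two different sequences $b,b'$ give the same pair.

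Let $\eta^\frown\xi\subseteq b$ and $\eta^\frown\zeta\subseteq b'$ with $\xi\neq\zeta$. The preimages of $X_{\eta,\xi}$ and $X_{\eta,\zeta}$ in $T_z^{i_b}$ both belong to $F_b=F_{b'}$. Thus $r'_b$ forces $X_{\eta,\xi}\cap X_{\eta,\zeta}\in\dot u_{z_\eta}$, contradicting $r'_b\leq r_\eta$. \QED

\begin{lemma}\label{narrow}
If some $\theta^+$-closed forcing has a weak thread, then there are $i<\theta$ and a cofinal $Z\subseteq\Lambda$ such that
\[(\forall y,z\in Z)\big(y\leq z\ \Rightarrow\ (\exists t\in T^i_z)(t\rest y\in T^i_y)\big).\]
\end{lemma}

\noindent PROOF: Take $r,\sigma$ from \ref{sat}. By the completeness of $\dot u_z$, for each $z$ some $T_z^i$ is nonzero in $A^r_z$. So there is one $i$ for which the set $Z_0$ of such $z$ is cofinal. For $z\in Z_0$ let $a_z\in A^r_z$ be the class of $T^i_z$. Note that $A^r_z$ has at most $2^{\mu_i}$ elements below $a_z$.

In the completion of $A^r$ put $w_y=\bigvee\{a_z:z\in Z_0,\ z\geq y\}$. These elements decrease with $y$. By the $\sigma$-cc and directedness there is $y_0$ such that $w_y=w_{y_0}$ for all $y\geq y_0$.

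Fix $y\geq y_0$. Choose a set $C\subseteq\{x\in Z_0:x\geq y\}$ of size $<\sigma$ with $\bigvee_{x\in C}a_x=w_{y_0}$. If $z\in Z_0$ and $y_0\leq z\leq y$, then
\[a_z=\bigvee_{x\in C}(a_z\wedge a_x),\qquad\mbox{and}\qquad a_z\wedge a_x\in A^r_x\ \mbox{ for }x\in C.\]
So these $z$ give at most $\tau=2^{\mu_i\cdot\sigma}<\mu$ different elements $a_z$.

The bound $\tau$ does not depend on $y$, and any $\tau^+$ members of $\Lambda$ lie below a single $y$. Hence the whole set $\{a_z:z\in Z_0,\ z\geq y_0\}$ has size $\leq\tau$. Therefore $a_z$ is constant on a cofinal set $Z\subseteq Z_0$. For $y\leq z$ in $Z$ we have $a_y\wedge a_z\neq0$, so $T_z^i$ meets the preimage of $T^i_y$. \QED

\begin{lemma}\label{back}
If a $\theta^+$-closed forcing adds a thread, then there is a thread in $V$.
\end{lemma}

\noindent PROOF: Apply \ref{sat} to the principal ultrafilters given by a name $\dot b$ for a thread. Let $S_z$ be the set of those $t\in T_z$ which some extension of $r$ forces to be $\dot b(z)$. Then $0<|S_z|<\sigma$, and $S_z$ maps onto $S_y$ for $y\leq z$.

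We claim that for some $y$ all the maps $S_z\to S_y$ (for $z\geq y$) are injective. Otherwise choose an increasing sequence $\langle y_\xi:\xi<\mu\rangle$ such that no map $S_{y_{\xi+1}}\to S_{y_\xi}$ is injective, and let $z$ be an upper bound. The maps $S_z\to S_{y_\xi}$ induce $\mu$ different partitions of $S_z$. This is impossible as $2^\sigma<\mu$.

Any element of $S_y$ now determines a thread. \QED

\noindent PROOF of \ref{crit}: Choose $t_x\in T_x$ for $x\in\Lambda$, and let $\dot U$ be given by $\circledast_\mu$ for $\chi=\theta$. Putting $X\in\dot u_z$ if and only if $\{x\geq z:t_x\rest z\in X\}\in\dot U$ defines a weak thread. Let $i$ and $Z$ be as in \ref{narrow}, and enumerate $T^i_z=\{t_{z,\xi}:\xi<\mu_i\}$.

The order $Z$ is $\mu^+$-directed. Apply $\circledast_\mu$ to $Z$ and $\chi=\mu_i$, and work in the resulting extension with the ultrafilter $U$. By \ref{narrow} and the completeness of $U$, for each $y\in Z$ there are $\xi,\zeta<\mu_i$ such that
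\[\{z\in Z:z\geq y\ \&\ t_{z,\zeta}\rest y=t_{y,\xi}\}\in U.\]
As $Z$ is still $\mu_i^+$-directed, one pair $(\xi,\zeta)$ works for all $y$ in a cofinal set $Y$. If $y\leq y'$ are in $Y$, then any $z$ belonging to both of the corresponding sets shows that $t_{y',\xi}\rest y=t_{y,\xi}$. Thus $\langle t_{y,\xi}:y\in Y\rangle$ extends to a thread. By \ref{back} there is a thread in $V$. \QED

\subsection{Proof of Theorem A.}
We may assume GCH, which can be forced while preserving all supercompact cardinals \cite{Me}. Cutting the universe at the least inaccessible limit of supercompact cardinals, if there is one, we may also assume that every limit of supercompact cardinals is singular.

Let $\kappa_0=\omega$, let $\kappa_{\alpha+1}$ be the least supercompact above $\kappa_\alpha$, and for limit $\alpha$ let $\kappa_\alpha=(\sup_{\gamma<\alpha}\kappa_\gamma)^+$. Force with the full support iteration of the collapses $\Col(\kappa_\alpha,{<}\kappa_{\alpha+1})$. This is the kind of model used in \cite{LH}. The tail from stage $\alpha$ on is $\kappa_\alpha$-directed closed. The extension $V[G]$ satisfies ZFC and GCH, and its infinite regular cardinals are the $\kappa_\alpha$.

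Let $\mu$ be singular in $V[G]$. Each $\mu$-system belongs to $V[G_\beta]$ for some $\beta$ with $\kappa_\beta>\mu$. By \ref{crit} it is enough to prove $\circledast_\mu$ in every such $V[G_\beta]$.

Given $\chi$ and $\Lambda$, where we take $\Lambda$ to be an order on a cardinal, choose $\alpha$ with $\chi<\kappa_\alpha<\mu$. Put $\nu=\kappa_\alpha$ and $\kappa=\kappa_{\alpha+1}$. In $V[G_\alpha]$ the cardinal $\kappa$ is supercompact, and $V[G_\beta]$ is an extension of $V[G_\alpha]$ by $\Col(\nu,{<}\kappa)*\dot\bQ$ with $\dot\bQ$ being $\kappa$-directed closed. Let $j:V[G_\alpha]\to M$ be a $\tau$-supercompactness embedding with critical point $\kappa$, where $\tau$ is above the sizes of $\Lambda$ and of this forcing.

By the absorption property of the collapse (see \cite{Cu}), $\Col(\nu,{<}j(\kappa))$ is equivalent to $\Col(\nu,{<}\kappa)*\dot\bQ$ followed by a $\nu$-closed forcing. Force with this last factor and lift $j$ through the collapse. The pointwise image of the $\bQ$-generic filter is then a directed subset of $j(\bQ)$ of size $<j(\kappa)$, and it belongs to the extension of $M$. Force with $j(\bQ)$ below a lower bound of it.

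Altogether, a $\nu$-closed forcing over $V[G_\beta]$ has lifted $j$ to $V[G_\beta]$. Since $j(\Lambda)$ is $j(\kappa)$-directed, $j[\Lambda]$ has an upper bound $z^*$ in it. The ultrafilter $\{X\subseteq\Lambda:z^*\in j(X)\}$ satisfies (a), and (b) follows from $\nu$-closure. \QED

\section{Specializing trees}

In this section $\nu$ is regular and uncountable, $\kappa=\nu^+$, and we assume:
\begin{description}
\item[(A)] $\bR$ is a $\nu$-closed forcing and $\dot U$ is an $\bR$-name for a nonprincipal $\kappa$-complete $V$-ultrafilter on $\kappa$,
\item[(B)] $\bS$ is a $\nu$-cc forcing of size $\leq\nu$.
\end{description}
A {\em tree} here is a tree order on $\kappa\times\nu$ whose $\eta$-th level is $\{\eta\}\times\nu$. It is {\em Aronszajn} if no chain meets all levels. The disjoint union of $\nu$ copies of any $\kappa$-Aronszajn tree can be put in this form.

\begin{definition}\label{scheme}
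A {\em scheme} is a sequence $\langle u_\gamma,\dot T_\gamma:\gamma\in I\rangle$, where $I$ is a set of ordinals, satisfying the following recursive demands. Call $v\subseteq I$ {\em closed} if $u_\gamma\subseteq v$ for all $\gamma\in v$.
\begin{enumerate}
\item $u_\gamma$ is a closed subset of $I\cap\gamma$, and $\dot T_\gamma$ is an $\bS\times\bL_{u_\gamma}$-name for an Aronszajn tree.
\item For closed $v$, the forcing $\bL_v$ consists of the sets $p\subseteq v\times(\kappa\times\nu)\times\nu$ of size $<\nu$ such that for all $\gamma\in v$:

$p\rest u_\gamma\in\bL_{u_\gamma}$, and if $(\gamma,t,i),(\gamma,t',i)\in p$, $t\neq t'$, then $(1,p\rest u_\gamma)$ forces that $t,t'$ are incomparable in $\dot T_\gamma$.
\end{enumerate}
Here $p\rest u$ is the set of triples in $p$ with first coordinate in $u$. The order is reverse inclusion. We call $\gamma$ the {\em index} and $t$ the {\em node} of a triple $(\gamma,t,i)$.
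\end{definition}

\begin{fact}\label{basic}
\begin{enumerate}
\item If $u\subseteq v$ are closed, $p\in\bL_v$ and $p\rest u\subseteq q\in\bL_u$, then $p\cup q\in\bL_v$. Hence $\bL_u$ is a complete suborder of $\bL_v$.
\item The union of a directed set of fewer than $\nu$ conditions is a condition.
\item $\bS\times\bL_I$ forces that each $\dot T_\gamma$ is a union of $\nu$ antichains.
\end{enumerate}
\end{fact}

\noindent PROOF: For 1) and 2) check the demand at $\gamma$ by induction on $\gamma$. For 3) note that $(\gamma,t,i)$ can be added to $p$ whenever $i$ does not occur in $p$. \QED

\begin{theorem}\label{cc}
For every scheme, $\bS\times\bL_I$ satisfies the $\kappa$-cc.
\end{theorem}

\noindent PROOF: As $|\bS|<\kappa$, it is enough to treat $\bL_I$. We write $r\Vdash(\forall^*\xi)\varphi(\xi)$ if $r$ forces that the ground model set $\{\xi<\kappa:\varphi(\xi)\}$ is in $\dot U$. We then say that $\varphi$ holds almost everywhere (a.e.).

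For closed $v$ let $\bJ_v$ be the set of pairs $(r,E)$ such that $r\in\bR$, $E$ is a set of fewer than $\nu$ functions from $\kappa$ to $I\times(\kappa\times\nu)\times\nu$, and
\[r\Vdash(\forall^*\xi)\big(E(\xi)\in\bL_v\big),\qquad\mbox{where }E(\xi)=\{e(\xi):e\in E\}.\]
Put $(r',E')\leq(r,E)$ if $r'\leq r$ and $E'\supseteq E$. This order is $\nu$-closed: take a lower bound of the first coordinates and the union of the second ones.

Suppose that $r\Vdash(\forall^*\xi)(E(\xi)\subseteq p_\xi\in\bL_v)$. Then some $(r',E')\leq(r,E)$ has $E'(\xi)=p_\xi$ a.e. Indeed, extend $r$ to make $|p_\xi|$ constant a.e., and add to $E$ functions enumerating the $p_\xi$.

For $k\in\bL_v$ let $\hat k=(1,E_k)$, where $E_k$ consists of the constant functions with values in $k$. By the previous paragraph, $(r,E)$ is incompatible with $\hat k$ exactly when $r$ forces that $E(\xi)$ is incompatible with $k$ a.e.

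Call $(r,E)$ {\em tidy} if for each $e\in E$ one of the following holds:
\begin{itemize}
\item $e$ is {\em fixed}: for some triple $a$, $r$ forces that $e(\xi)=a$ a.e.;
\item $e$ {\em floats at $\gamma$}: $r$ forces that $e(\xi)$ has index $\gamma$ a.e., and that for each $\eta<\kappa$ its node has height $>\eta$ a.e.;
\item $e$ {\em drifts}: for each $\gamma$, $r$ forces that the index of $e(\xi)$ differs from $\gamma$ a.e.
\end{itemize}
The {\em root} is the set of the values $a$ of the fixed functions. By the closure of $\bR$ and the completeness of $\dot U$, any pair can be made tidy by extending $r$. The lower bound described above of a decreasing sequence of tidy pairs is tidy, and its root is the union of their roots.

Let $e$ float at $\gamma$. For $s\in\bS$, a node $t$ and a pair $x=(r,E)$, write $(s,x)\vdash t<e$ if $r$ forces that for almost all $\xi$
\[(s,E(\xi)\rest u_\gamma)\Vdash\mbox{``$t$ is below the node of $e(\xi)$ in $\dot T_\gamma$''}.\]
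Let $x=(r,E)$ and $y=(r',F)$ be tidy, and let $e\in E$ and $f\in F$ float at the same $\gamma$. We say that $s$ {\em splits} $e,f$ if there are distinct nodes $t,t'$ on one level with $(s,x)\vdash t<e$ and $(s,y)\vdash t'<f$. This is preserved when $x,y$ are extended. We call $x,y$ {\em separated} if for all such $e,f$ there is a maximal antichain of $\bS$ all of whose members split $e,f$.

By induction on the order type of a closed set $v$ we prove:
\begin{description}
\item[$(*)_v$] any two tidy members of $\bJ_v$ with the same root have tidy extensions which are separated and have the same root.
\end{description}

\begin{claim}\label{cl1}
Assume $(*)_v$. Let $x=(r,E)$ and $y=(r',F)$ in $\bJ_v$ be tidy with the same root.
\begin{enumerate}
\item If $r\Vdash X\in\dot U$ and $r'\Vdash Y\in\dot U$, then there are $\xi\in X$ and $\zeta\in Y$ such that $\xi<\zeta$ and $E(\xi),F(\zeta)$ are compatible conditions.
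\item $\bL_v$ satisfies the $\kappa$-cc, and $k\mapsto\hat k$ is a complete embedding of $\bL_v$ into $\bJ_v$.
\item There is $h\in\bL_v$ such that for all $k\leq h$, $\hat k$ is compatible with $x$ and is compatible with $y$.
\end{enumerate}
\end{claim}
Proof of the claim: 1) We may assume that $x,y$ are separated. Fix witnesses for this; there are fewer than $\nu$ of them. Choose $\xi\in X$ such that:
\begin{itemize}
\item $E(\xi)\in\bL_v$, and the fixed and floating members of $E$ have their prescribed values and indices at $\xi$,
\item the statements about $x$ which witness separation hold at $\xi$,
\item no drifting member of $E$ has at $\xi$ the index of a fixed or floating member of $F$.
\end{itemize}
This is possible because $r$ forces that the set of such $\xi$ is in $\dot U$. Next choose $\zeta\in Y\setminus(\xi+1)$ satisfying the first two demands for $y$, and such that no drifting member of $F$ has at $\zeta$ an index occurring in $E(\xi)$.

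We check by induction on $\gamma$ that $p=E(\xi)\cup F(\zeta)$ satisfies the demand of \ref{scheme}(2) at $\gamma$. Only a pair of triples $e(\xi),f(\zeta)$ with $e\in E$, $f\in F$, both of index $\gamma$, needs attention. Neither $e$ nor $f$ drifts. If one of them is fixed, then its value lies in the common root, so both triples lie in $E(\xi)$ or both lie in $F(\zeta)$. If both float, then for each $s$ in a maximal antichain $(s,p\rest u_\gamma)$ forces that the two nodes have distinct predecessors on some level. So $(1,p\rest u_\gamma)$ forces that they are incomparable.

2) Given conditions $p_\xi$ for $\xi<\kappa$, take a tidy $(r,E)$ with $E(\xi)=p_\xi$ a.e.\ and apply 1) to two copies of it. This gives the $\kappa$-cc.

The map $k\mapsto\hat k$ preserves order and incompatibility. Let $A$ be a maximal antichain of $\bL_v$ and let $(r,E)\in\bJ_v$. As $|A|<\kappa$, some extension of $r$ forces that a single $k\in A$ is compatible with $E(\xi)$ a.e. So $\hat k$ is compatible with $(r,E)$.

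3) Otherwise there is a maximal antichain $A_0\cup A_1$ of $\bL_v$ such that $\hat k$ is incompatible with $x$ for $k\in A_0$, and with $y$ for $k\in A_1$. It has size $<\kappa$. By 1) there are compatible $E(\xi)$ and $F(\zeta)$, the first incompatible with all members of $A_0$ and the second with all members of $A_1$. This contradicts maximality.

\begin{claim}\label{cl2}
Let $\gamma\in v$ and assume $(*)_{u_\gamma}$. Let $x=(r,E)$ and $y=(r',F)$ in $\bJ_v$ be tidy with the same root, let $e\in E$ and $f\in F$ float at $\gamma$, and let $s\in\bS$. Then $x,y$ have tidy extensions with the same root for which some $s'\leq s$ splits $e,f$.
\end{claim}
Proof of the claim: Put $u=u_\gamma$. Extend $r$ to decide, for each member of $E$, whether its index is in $u$ a.e. Keeping the members for which it is, we get a tidy $x^u\in\bJ_u$. Define $y^u$ in the same way. These two pairs have the same root.

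Take $h\in\bL_u$ for $x^u,y^u$ from \ref{cl1}(3), and let $g\times G$ be $\bS\times\bL_u$-generic with $(s,h)\in g\times G$. Call $z\in\bJ_u$ {\em positive} if it is compatible with $\hat k$ for all $k\in G$. Thus $x^u$ and $y^u$ are positive. By \ref{cl1}(2), the pairs $(s_1,z)$ with $s_1\in g$ and $z$ positive form the quotient of $\bS\times\bJ_u$ by $g\times G$. So below each such pair there is another one in any given dense open set from $V$.

Let $\Sigma_x$ be the set of nodes $t$ such that $(s_1,z)\vdash t<e$ for some $s_1\in g$ and some positive $z\leq x^u$. Define $\Sigma_y$ similarly from $y^u$ and $f$.

For each $\eta<\kappa$, the pairs $(s_1,z)$ with $(s_1,z)\vdash t<e$ for some $t$ of height $\eta$ are dense below $(1,x^u)$. To see this, decide for each $\xi$ the predecessor at level $\eta$ of the node of $e(\xi)$. Then make this predecessor and the deciding member of $\bS$ constant a.e., using that each has at most $\nu$ possible values. Hence $\Sigma_x$ meets every level, and so does $\Sigma_y$.

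We show that some $t\in\Sigma_x$ and $t'\in\Sigma_y$ are distinct and on the same level. If not, $\Sigma_x$ has exactly one node $t_\eta$ on each level $\eta$. Given $\eta<\eta'$, density gives $s_1\in g$ and a positive $z=(r_1,E_1)$ with both $(s_1,z)\vdash t_\eta<e$ and $(s_1,z)\vdash t_{\eta'}<e$. So $(s_1,E_1(\xi))$ forces $t_\eta<t_{\eta'}$ for almost all $\xi$. As $z$ is positive, no member of $g\times G$ forces the opposite. Thus $\Sigma_x$ is a chain meeting all levels of the tree $T_\gamma$, which is impossible.

Fix such $t,t'$. We get $s'\leq s$ in $g$ and positive $z_0\leq x^u$, $z_1\leq y^u$ with $(s',z_0)\vdash t<e$ and $(s',z_1)\vdash t'<f$. It remains to make the roots equal.

The root of a positive tidy $z$ is contained in a member of $G$. Indeed, any $k$ with $\hat k$ compatible with $z$ has an extension containing that root. Also, for $k\in G$, every positive pair has a positive tidy extension whose root contains $k$. So, working in $V[G]$, we can extend $z_0$ and $z_1$ alternately $\omega$ times to positive tidy pairs, each time including the root of the other one.

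The two resulting sequences belong to $V$, because $\bL_u$ is $\nu$-closed. They have tidy lower bounds $(r_0,E_0)$ and $(r_1,F_1)$ with the same root. By \ref{basic}(1), $(r_0,E\cup E_0)$ and $(r_1,F\cup F_1)$ belong to $\bJ_v$, and they are as required.
\medskip

Now we prove $(*)_v$. For $\gamma\in v$ the set $u_\gamma$ has smaller order type than $v$, so \ref{cl2} applies. To handle one pair $e,f$, apply \ref{cl2} repeatedly, each time to an $s$ incompatible with all the $s'$ obtained so far, and take lower bounds at limit steps. By the $\nu$-cc this yields a maximal antichain after fewer than $\nu$ steps.

In the same way we handle, in fewer than $\nu$ steps, all the pairs $e,f$ present at the start. New floating functions may appear, so we repeat the procedure $\omega$ times. The final lower bounds are separated and have the same root. The theorem follows from $(*)_I$ and \ref{cl1}(2). \QED

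\section{Two successive cardinals}

\subsection{Tools.}
A projection $\pi:\bQ\to\bP$ onto a $\nu$-closed $\bP$ will be called {\em $\nu$-closed} if the following holds. Whenever $\langle q_i:i<\rho\rangle$ is decreasing, $\rho<\nu$, and $p$ is a lower bound of the $\pi(q_i)$, there is a lower bound $q$ of the $q_i$ with $\pi(q)\leq p$.

\begin{fact}\label{quot}
If $\pi$ is a $\nu$-closed projection and $G\subseteq\bP$ is generic, then the quotient $\bQ/G=\{q:\pi(q)\in G\}$ is $\nu$-closed in $V[G]$.
\end{fact}

\noindent PROOF: A decreasing sequence of length $<\nu$ in the quotient lies in $V$, and $G$ contains a lower bound $p$ of its image. The images of the lower bounds of the sequence are dense below $p$, so one of them is in $G$. \QED

For example, let $\bP$ be $\nu$-closed, let $\dot\bQ$ be forced to be $\nu$-closed, and let $\bT$ be the term forcing of $\dot\bQ$. Then the identity $\bP\times\bT\to\bP*\dot\bQ$ is a $\nu$-closed projection. Given a lower bound $(p,\dot q)$ in $\bP*\dot\bQ$, take a name equal to $\dot q$ if $p$ is in the generic filter, and to some lower bound of the given terms otherwise.

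We need two preservation results of Unger.

\begin{fact}\label{unger}
\begin{enumerate}
\item {\rm\cite{U1}} Let $\delta\leq2^\nu$ be regular, let $\bP$ be $\nu^+$-cc and let $\bQ$ be $\nu^+$-closed. Then forcing with $\bQ$ over $V^{\bP}$ adds no cofinal branch to a $\delta$-tree of $V^{\bP}$.
\item {\rm\cite{U2}} If $\kappa$ is regular and $\bP\times\bP$ is $\kappa$-cc, then $\bP$ has the $\kappa$-approximation property. In particular it adds no cofinal branch to a tree whose height has cofinality $\geq\kappa$.
\end{enumerate}
\end{fact}

\subsection{The forcing.}
Assume that $\nu=\nu^{<\nu}$ is regular and uncountable, that $\nu<\kappa<\delta$ with $\kappa$ and $\delta$ indestructibly supercompact, and that $\bS$ is a $\nu$-cc forcing of size $\leq\nu$.

Put $\bA_\alpha=\Col(\nu,{<}\kappa)\times\Add(\nu,\alpha)$. Let $\bH=\bH_\delta$ consist of the pairs $(a,q)$ such that $a\in\bA_\delta$, $q$ is a function with $\dom(q)\in[\delta\setminus\kappa]^{<\kappa}$, and each $q(\alpha)$ is an $\bA_\alpha$-name for a condition in $\Add(\kappa,1)$. We let $(a',q')\leq(a,q)$ if $a'\leq a$, $\dom(q')\supseteq\dom(q)$ and $a'\rest\alpha\Vdash q'(\alpha)\leq q(\alpha)$ for $\alpha\in\dom(q)$.

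This is the collapse of $\kappa$ to $\n^{}\!\!\phantom{.}\nu^+$ followed by Mitchell's forcing. The following properties are standard (\cite{Mi}, \cite{Ab}, \cite{CF}).
\begin{description}
\item[(H1)] $\bH$ is $\nu$-directed closed, $\delta$-cc and of size $\delta$. It forces $\kappa=\nu^+$ and $2^\nu=2^\kappa=\kappa^+=\delta$.
\item[(H2)] The forcing $\bT$ of the conditions $(1,q)$ is $\kappa$-directed closed, and the natural map $\bA_\delta\times\bT\to\bH$ is a projection.
\item[(H3)] For inaccessible $\delta'>\delta$, restriction is a projection $\bH_{\delta'}\to\bH$. In $V^{\bH}$ the quotient is a projection of $\Add(\nu,\delta')\times\bT'$, where $\bT'$ is $\kappa$-closed.
\end{description}
The projection in (H2) is $\nu$-closed, by mixing names as above. So is the restriction in (H3): take lower bounds on the coordinates $\geq\delta$.

\begin{lemma}\label{gm}
Assumptions (A) and (B) of Section 2 hold in $V^{\bH}$.
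\end{lemma}

\noindent PROOF: (B) follows from Easton's lemma. For (A), let $H\subseteq\bH$ be generic. By \ref{quot}, a $\nu$-closed forcing over $V[H]$ produces an extension $V[K][A]$ with $K\times A$ generic for $\bT\times\bA_\delta$.

In $V[K]$ the cardinal $\kappa$ is measurable; let $i$ be a normal ultrapower embedding. Then $i(\bA_\delta)$ is the product of $i[\bA_\delta]$ and
\[\Col(\nu,[\kappa,i(\kappa)))\times\Add(\nu,i(\delta)\setminus i[\delta]).\]
The displayed forcing is $\nu$-closed in $V[K][A]$, and forcing with it lifts $i$ to $V[K][A]$. Now take $\{X\in{\cal P}(\kappa)^{V[H]}:\kappa\in i(X)\}$. \QED

In $V^{\bH}$ choose a scheme with $I=\delta$ and $u_\gamma=\gamma$ such that every $\kappa$-Aronszajn tree of the extension by $\bS\times\bL_\delta$ embeds into some $T_\gamma$. The usual bookkeeping achieves this. By \ref{cc} each tree has a name of size $\leq\kappa$, so it appears at a stage $\gamma<\delta$, and there are $\delta^\kappa=\delta$ such names. Where a name fails to give an Aronszajn tree we replace it by a fixed special one, which exists since $\nu^{<\nu}=\nu$.

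Put $\bL=\bL_\delta$ and
\[\bB=\bB(\nu,\kappa,\delta,\bS)=\bH*\dot\bL.\]
This forcing is $\nu$-directed closed, $\delta$-cc and of size $\delta$. Note that it is defined in $V$, without the $\bS$-generic filter.

\begin{proposition}\label{block}
Let $V'$ be an extension of $V$ by a $\delta$-directed closed forcing.
\begin{enumerate}
\item Let $j:V'\to M$ have critical point $\delta$, with $M$ closed under $\delta$-sequences. Then $j(\bB)$ is equivalent to $\bB$ followed by a forcing which is $\nu$-closed in $(V')^{\bB}$. After this forcing $j$ lifts to $(V')^{\bS\times\bB}$.
\item In $(V')^{\bS\times\bB}$ the cardinal $\nu$ is regular, $\kappa=\nu^+$, $\delta=\kappa^+$, all $\kappa$-Aronszajn trees are special, and there are no $\delta$-Aronszajn trees.
\end{enumerate}
\end{proposition}

\noindent PROOF: By Easton's lemma, passing to $V'$ adds no sequences of length $<\delta$ to $V^{\bS\times\bB}$. In $V'$ the cardinals $\kappa,\delta$ are still indestructibly supercompact, $\bH$ has the same definition, and our scheme is still a scheme over $(V')^{\bH}$. Let $g\times(H*L)$ be $\bS\times\bB$-generic over $V'$.
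\medskip

1) We have $j(\bH)=\bH_{j(\delta)}$ as computed in $M$. If $H^*\supseteq H$ is generic for it, then $j$ lifts to $V'[H]\to M[H^*]$. For $\gamma<\delta$ the objects $\bL_\gamma$ and $\dot T_\gamma$ have hereditary size $<\delta$ in $V'[H]$, so $j$ fixes them. Hence $\bL$ is the initial part of length $\delta$ of $j(\bL)$, and $j$ is the identity on it.

By \ref{basic} the restriction $j(\bL)\to\bL$ is a $\nu$-closed projection. So the required forcing is $j(\bH)/H$ followed by $j(\bL)/L$. It is $\nu$-closed by \ref{quot} and the closure of $M$. As $j(\bS)=\bS$, the embedding lifts.
\medskip

2) Everything but the last assertion follows from (H1), \ref{basic}(3), \ref{cc} and Easton's lemma. Suppose that $T$ is a $\delta$-Aronszajn tree in $V'[g][H][L]$, with underlying set $\delta$. Take $j$ as in 1). Then $T$ belongs to $N=M[H][g\times L]$ and has no cofinal branch there.

Let $K\times A$ be generic over $V'[g][H][L]$ for the product $\bT'\times\Add(\nu,j(\delta))$ given by (H3) in $M[H]$. Let $H^*$ be the induced filter on $j(\bH)$, and let $L^*$ be generic for $j(\bL)/L$. After lifting $j$, a node of $j(T)$ at level $\delta$ gives a cofinal branch of $T$ in $M[H^*][g\times L^*]$. We show in three steps that there is no such branch.

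First, in $M[H]$ we have $2^\nu=\delta$, the forcing $\bS\times\bL$ is $\kappa$-cc, and $\bT'$ is $\kappa$-closed. By \ref{unger}(1), $T$ has no cofinal branch in $N[K]$. By Easton's lemma $\kappa$ is regular and $\cf(\delta)\geq\kappa$ in $N[K]$.

Second, the square of $\Add(\nu,j(\delta))$ is $\kappa$-Knaster in $M[H]$. So its product with $\bS\times\bL$ is $\kappa$-cc in $M[H]$, and by Easton's lemma in $M[H][K]$. Thus this square is $\kappa$-cc in $N[K]$. By \ref{unger}(2), $T$ has no cofinal branch in $N[K][A]$, and $\cf(\delta)\geq\kappa$ there. The same then holds in the inner model $M[H^*][g\times L]$.

Third, by elementarity (A) and (B) hold in $M[H^*]$, and $j(\bL)$ is given there by a scheme. Form a new scheme from its first $\delta$ coordinates and two copies of the remaining ones. For $\gamma$ in either copy let $u_\gamma$ consist of $\delta$ and the earlier coordinates of the same copy. The product of $\bS$ with the forcing of this scheme is equivalent to
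\[(\bS\times\bL)*\big(j(\bL)/\dot L\times j(\bL)/\dot L\big),\]
and it is $\kappa$-cc by \ref{cc}. So the square of $j(\bL)/L$ is $\kappa$-cc in $M[H^*][g\times L]$. By \ref{unger}(2), $T$ has no cofinal branch in $M[H^*][g\times L^*]$, a contradiction. \QED

\section{Proof of Theorem B}

\subsection{The iteration.}
Use the first supercompact cardinal to force PFA with $2^{\aleph_1}=\aleph_2$, and then cut the universe as in Section 1. So we may assume that $V$ satisfies PFA and $2^{\aleph_1}=\aleph_2$, that there is a proper class of supercompact cardinals, and that every limit $\mu$ of them is singular. By Solovay's theorem $2^\mu=\mu^+$ for each such $\mu$.

We define a full support iteration $\langle\bP_\alpha,\dot\bQ_\alpha\rangle$ of length Ord and regular cardinals $\rho_\alpha$. We keep $|\bP_\alpha|\leq\rho_\alpha$ and $\Vdash_{\bP_\alpha}\rho_\alpha^{<\rho_\alpha}=\rho_\alpha$. Let $\rho_0=\aleph_2$, and for limit $\alpha$ let $\rho_\alpha=(\sup_{\gamma<\alpha}\rho_\gamma)^+$.

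At stage $\alpha$ let $\kappa_0<\delta_0<\kappa_1<\delta_1<\cdots$ be the first $\omega$ supercompact cardinals of $V$ above $\rho_\alpha$. They remain supercompact after $\bP_\alpha$. Let $\mu_\alpha$ be their supremum and put $\rho_{\alpha+1}=\mu_\alpha^+$. The forcing $\bQ_\alpha$ has two parts.
\begin{enumerate}
\item Make all the $\kappa_n,\delta_n$ indestructible by a full support iteration of Laver preparations \cite{La}. Each preparation acts only above $\rho_\alpha^+$ and above the cardinals already treated. Call the resulting model $V_0$.
\item In $V_0$ put $\nu_0=\rho_\alpha$ and $\nu_{n+1}=\delta_n$, let $\bS_0$ be trivial, and define
\[\bB_n=\bB(\nu_n,\kappa_n,\delta_n,\bS_n),\qquad\bS_{n+1}=\bS_n\times\bB_n.\]
By induction $\bS_n$ is $\nu_n$-cc and of size $\leq\nu_n$, so the definition makes sense. Force with the full product $\prod_{n<\omega}\bB_n$.
\end{enumerate}
The forcing $\bQ_\alpha$ is $\rho_\alpha$-directed closed, and so is the tail of the iteration from stage $\alpha$ on. Hence the final model $V[G]$ satisfies ZFC.

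Let $\mu$ be a limit of supercompact cardinals of $V$. For arbitrarily large $\chi<\mu$, the forcing can be factored into finitely many pieces, each of which has size $<\mu$ or adds no $\chi$-sequences. Three things follow.
\begin{itemize}
\item $\mu$ remains a singular strong limit cardinal.
\item Every set of ordinals of size $<\mu$ is covered by a set of size $<\mu$ from $V$. So $\mu^+$ is preserved, since otherwise its cofinality would be $<\mu$.
\item $2^\mu=\mu^{\cf(\mu)}=\mu^+$ continues to hold.
\end{itemize}
This verifies the inductive demands on $\rho_\alpha$.

In $V_0$ the product $\prod_{m>n}\bB_m$ is $\delta_n$-directed closed. So \ref{block}(2) applies with $V'$ the extension by this product. Later stages add no subsets of $\mu_\alpha$. Therefore in $V[G]$ we have $\kappa_n=\nu_n^+$ and $\delta_n=\kappa_n^+$, all $\kappa_n$-Aronszajn trees are special, and there are no $\delta_n$-Aronszajn trees.

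PFA is preserved by $\aleph_2$-closed forcing \cite{KY}, so it holds after every stage. Hence in $V[G]$ all $\aleph_1$-Aronszajn trees are special and there are no $\aleph_2$-Aronszajn trees \cite{Ba}.

The remaining uncountable cardinals of $V[G]$ are the limits $\mu$ of supercompact cardinals of $V$ and their successors. Every $\mu^+$-tree belongs to $V[G_\beta]$ for some $\beta$ with $\rho_\beta>\mu$. By \ref{crit}, the next lemma completes the proof of Theorem B.

\subsection{The criterion holds.}

\begin{lemma}
Let $\mu$ be a singular cardinal of $V[G]$ and let $\rho_\beta>\mu$. Then $N=V[G_\beta]$ satisfies $\circledast_\mu$.
\end{lemma}

\noindent PROOF: In $N$ let $\theta=\cf(\mu)\leq\chi<\mu$, and let $\Lambda$ be a $\mu^+$-directed order on a cardinal $\tau$. Choose a stage $\alpha<\beta$ and $n<\omega$ such that, in the notation of stage $\alpha$,
\[\theta<\rho_\alpha,\qquad\chi<\nu_n,\qquad\delta_n<\mu.\]
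If $\mu=\mu_\alpha$ for some $\alpha$, then $\theta=\omega$ and this $\alpha$ works. Otherwise $\mu$ is a limit of the $\rho_\alpha$ and any large enough $\alpha$ with $\rho_\alpha<\mu$ works.

Let $V_1\subseteq N$ be the extension of $V_0$ by $\prod_{m>n}\bB_m$. Then $N$ is an extension of $V_1$ by $\bS_{n+1}*\dot\bQ$, where $\dot\bQ$ is the iteration from stage $\alpha+1$ to stage $\beta$. Let $g$ be the $\bS_{n+1}$-generic filter.

In $V_1$ the term forcing $\bT$ of $\dot\bQ$ is $\delta_n$-directed closed, and $\bS_{n+1}\times\bT\to\bS_{n+1}*\dot\bQ$ is a $\rho_\alpha$-closed projection. By \ref{quot}, a $\rho_\alpha$-closed forcing over $N$ produces a model $V_2[g]$, where $V_2$ is a $\bT$-generic extension of $V_1$.

The model $V_2$ is an extension of $V_0$ by a $\delta_n$-directed closed forcing, so $\delta_n$ is supercompact in it. Let $j:V_2\to M$ be a $(\tau+\delta_n)$-supercompactness embedding with critical point $\delta_n$. By \ref{block}(1), $j$ lifts to $V_2[g]$ after a forcing which is $\nu_n$-closed in $V_2^{\bB_n}$. As $\bS_n$ is $\rho_\alpha$-closed, this forcing is $\rho_\alpha$-closed in $V_2[g]$. Let $N^*$ be the resulting model. It is an extension of $N$ by a $\rho_\alpha$-closed, hence $\theta^+$-closed, forcing.

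We check (a). Since $\bS_{n+1}$ is $\delta_n$-cc, every subset of $\tau$ of size $<\delta_n$ in $V_2[g]$ is covered by a set of size $<\delta_n$ from $V_0\subseteq N$. So $\Lambda$ is $\delta_n$-directed in $V_2[g]$. By elementarity $j[\tau]$ has an upper bound $z^*$ in $j(\Lambda)$. The family $\{X\in{\cal P}(\Lambda)^N:z^*\in j(X)\}$ is a $\delta_n$-complete $N$-ultrafilter containing the cones.

We check (b). The model $N^*$ is an extension of $V_0$ by the product of a $\nu_n$-closed forcing and the $\nu_n$-cc forcing $\bS_n$. So every subset of $\tau$ of size $\leq\chi$ in $N^*$ is covered by a set of size $<\nu_n$ from $V_0$. Such a set has an upper bound in $\Lambda$. \QED

\section{Interval algebras and their ultraproducts}

Recall that $c(B)\leq d(B)\leq\pi(B)$ for every Boolean algebra $B$, where $\pi$ is the algebraic density. The next fact is classical (see \cite{To}); we include the short proof.

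\begin{fact}\label{int}
If $B$ is an interval algebra and $c(B)\leq\mu<\pi(B)$, then there is a $\mu^+$-Souslin tree.
\end{fact}

\noindent PROOF: Choose nonempty intervals $I_\alpha\in B$ for $\alpha<\mu^+$ as follows. The subalgebra generated by the intervals whose endpoints have been used before has size $\leq\mu$, so it is not dense. Take an interval containing no nonzero member of it. This interval has at most one earlier endpoint in its interior. If there is one, cut the interval there. Let $I_\alpha$ be a resulting piece.

Each earlier interval either properly contains $I_\alpha$ or is disjoint from it. So the $I_\alpha$ form a tree of size $\mu^+$ under reverse inclusion. An antichain of this tree is a disjoint family, and a chain gives a disjoint family by taking successive differences. Hence both have size $\leq\mu$. \QED

\begin{corollary}
The following hold in the model of Theorem B.
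\begin{enumerate}
\item $c(B)=d(B)=\pi(B)$ for every interval algebra $B$.
\item If $A$ is an interval algebra and $B$ is any Boolean algebra, then their free product has cellularity $\max\{c(A),c(B)\}$.
\item If $B_i$ (for $i<\kappa$) are interval algebras, $D$ is any ultrafilter on $\kappa$ and ${\rm inv}$ is one of $c,d,\pi$, then
\[{\rm inv}\Big(\prod_{i<\kappa}B_i/D\Big)=\Big|\prod_{i<\kappa}{\rm inv}(B_i)/D\Big|.\]
\end{enumerate}
\end{corollary}

\noindent PROOF: 1) follows from \ref{int}.

2) Let $\mu$ be the maximum. A disjoint family of size $\mu^+$ can be refined to one consisting of elements $a\wedge b$, with $b\in B$ and $a$ in a fixed dense subset of $A$ of size $\leq\mu$. Then $\mu^+$ of them have the same $a$, contradicting $c(B)\leq\mu$.

3) The model has no weakly inaccessible cardinals. So by the Erd\H os--Tarski theorem each $B_i$ has a disjoint family of size $c(B_i)$. Put $B=\prod_{i<\kappa}B_i/D$. Applying \L o\'s's theorem to these families and to dense subsets, as in \cite[Section 1]{RS}, we get
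\[\Big|\prod_{i<\kappa}c(B_i)/D\Big|\leq c(B)\leq d(B)\leq\pi(B)\leq\Big|\prod_{i<\kappa}\pi(B_i)/D\Big|.\]
The two ends are equal by 1). \QED

\noindent{\bf Remark:} The restriction to interval algebras cannot be dropped from 3). By \cite[Section 2]{RS} there are, in ZFC, algebras for which the density of the ultraproduct is smaller than the ultraproduct of the densities.
\medskip

Our methods leave the following open.

\begin{problem}
\begin{enumerate}
\item Is it consistent that spread, hereditary Lindel\"of degree and hereditary density agree on all Boolean algebras?
\item What is the consistency strength of the generalized Souslin hypothesis?
\end{enumerate}
\end{problem}

\end{document}
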